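\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Hyp}{\mathbb H}
\newcommand{\Hm}{\mathcal H}
\newcommand{\G}{\mathcal G}
\newcommand{\CC}{\mathcal C}
\newcommand{\eps}{\epsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\acts}{\curvearrowright}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\topdim}{\dim_{\rm top}}
\newcommand{\hdim}{\dim_{\rm H}}
\newcommand{\geo}{\partial_\infty}
\newcommand{\qs}{quasi-symmetric}
\newcommand{\qm}{quasi-M\"obius}

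\begin{document}

\title[Dimension rigidity for quasi-M\"obius actions]
{Dimension rigidity and a dimension gap for quasi-M\"obius group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a uniformly \qm\ group action on a compact perfect metric space
whose Hausdorff and topological dimensions both equal $n\ge1$. We show that
if the action is cocompact on triples, or merely has at most countably many
non-conical points, then it is \qs ally conjugate to a M\"obius action on
the $n$-sphere. Ahlfors regularity is not assumed. For actions that are
cocompact on triples and have no global fixed point, it is enough that the
Hausdorff dimension be less than $n+\eps$, where $\eps>0$ depends only on
$n$ and on the distortion, cocompactness, and uniform perfectness data.
\end{abstract}

\maketitle

\section{Introduction}

The Hausdorff dimension of a compact metric space is never smaller than its
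topological dimension, and in conformal dynamics equality tends to occur
only for round objects. The model result is Bowen's theorem \cite{Bowen} on
quasi-Fuchsian limit curves, which was carried over to higher dimensions and
variable curvature by Sullivan \cite{Sul}, Yue \cite{Yue}, and Bourdon
\cite{Bou2}. Bonk and Kleiner \cite[Theorem 1.1]{BK} found a version with no
ambient space. They proved that a uniformly \qm\ action on a compact Ahlfors
$n$-regular space of topological dimension $n$ is \qs ally conjugate to a
M\"obius action on $\Sph^n$, provided it is cocompact on triples.

Their theorem has since been extended to snowflaked spheres by Kinneberg
\cite{Kin} and to Lipschitz differentiability spaces by David \cite{Dav},
and a recent preprint of Sardar \cite{Sar} considers Bowditch boundaries.
These extensions retain Ahlfors regularity. For groups of M\"obius
transformations, Kapovich \cite{Kap} and Das, Simmons, and Urba\'nski
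\cite{DSU} have rigidity theorems without cocompactness.

For limit sets of convex cocompact isometric actions, regularity comes for
free from Patterson--Sullivan theory. For \qm\ actions it is a serious
restriction, since the hypotheses on the action survive every \qs\ change of
the metric. Our first theorem removes it, and weakens cocompactness at the
same time.

\begin{theorem}\label{main}
Let $n\ge 1$, and let $Z$ be a compact perfect metric space with
$$\topdim Z=\hdim Z=n.$$
Let $G\acts Z$ be a uniformly \qm\ action which is cocompact on triples, or,
more generally, for which all but countably many points are conical. Then
$G\acts Z$ is \qs ally conjugate to a M\"obius action on $\Sph^n$.
\end{theorem}

Definitions are given in Section~\ref{sec:qm}. The space is not assumed to
be doubling or to have $\sigma$-finite $n$-dimensional measure, and the group
need not be discrete. In particular, if the boundary of a hyperbolic group
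has topological dimension $n\ge1$, then either the group acts geometrically
on $\Hyp^{n+1}$, or \emph{every} metric in the conformal gauge of the
boundary has Hausdorff dimension greater than $n$. Larger sets of non-conical
points are allowed in Theorem~\ref{general}. On the other hand, ``all but
countably many'' cannot be replaced by ``$\Hm^n$-almost all''
(Proposition~\ref{counter}).

In the cocompact case the two dimensions need not even be equal.

\begin{theorem}\label{gap}
Given $n\ge1$, $\delta>0$, $\lambda\ge1$, and a distortion function $\eta$,
there is $\eps>0$ with the following property. Let $Z$ be a compact
$\lambda$-uniformly perfect metric space of diameter $1$, and let $G\acts Z$
be an $\eta$-\qm\ action which is $\delta$-cocompact on triples. Suppose that
$$\topdim Z=n\quad\text{and}\quad \hdim Z<n+\eps .$$
Then $Z$ is homeomorphic to $\Sph^n$. If no point of $Z$ is fixed by $G$,
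then $G\acts Z$ is \qs ally conjugate to a M\"obius action on $\Sph^n$.
\end{theorem}

Examples in Section~\ref{sec:ex} show that the fixed point hypothesis is
needed when $n\ge2$, and that $\eps$ cannot depend on $n$ and $\eta$ alone.
The proof is by compactness and gives no explicit value of $\eps$.

We also obtain a rigidity statement for isometric actions.

\begin{theorem}\label{cat}
Let $G$ act isometrically on a proper $\CAT(-1)$-space $X$, with limit set
$\Lambda$. Suppose that $\topdim\Lambda=\hdim\Lambda=n\ge1$, and that
$\Hm^n$-almost every point of $\Lambda$ is conical. Then $\Lambda$ is the
boundary of a convex $G$-invariant subset of $X$ isometric to $\Hyp^{n+1}$.
\end{theorem}

The condition on conical points holds for all geometrically finite actions.
The quasi-convex cocompact case is due to Bonk and Kleiner \cite{BK,BK2}.

Here is the plan of the proofs. In Section~\ref{sec:finite} we show that the
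bound on the Hausdorff dimension forces some limit of rescalings of $Z$ to
give finite $\Hm^n$-measure to the conical points in an open set. This
replaces the Patterson--Sullivan construction. Section~\ref{sec:piece}
produces a subset of positive measure that is bi-Lipschitz to a subset of
$\R^n$. Blowing up at a conical point of this subset leads to
Theorem~\ref{main}. For Theorem~\ref{gap} we take a limit of counterexamples
and show in Section~\ref{sec:limits} that it is a M\"obius action. In
Section~\ref{sec:gap} we deduce that the nearby actions were standard
already. A key ingredient there is the theorem of Breuillard, Green, and Tao
\cite{BGT} on approximate groups, which also underlies the related finiteness
theorems for torsion-free hyperbolic groups in \cite{BCGS}.

\medskip\noindent{\bf Notation.}
Metrics are usually called $d$, and a subscript as in $\diam_\rho$ signals
the use of another metric $\rho$. Open and closed balls are written $B(x,r)$
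and $\bar B(x,r)$. A set is \emph{$t$-separated} if its distinct points are
at distance at least $t$. The Hausdorff measure $\Hm^s$ is defined with the
sums $\sum(\diam A_i)^s$, and $|F|$ is the Lebesgue measure of $F\sub\R^n$.
M\"obius transformations may reverse orientation.

\section{Quasi-M\"obius maps and conical points}\label{sec:qm}

A \emph{distortion function} is a homeomorphism $\eta$ of $[0,\infty)$ with
$\eta(1)\ge1$. An injective map $f$ is \emph{$\eta$-\qm} if
$[fz_1,fz_2,fz_3,fz_4]\le\eta([z_1,z_2,z_3,z_4])$ for all distinct
$z_1,\dots,z_4$, where
$$[z_1,z_2,z_3,z_4]=\frac{d(z_1,z_3)d(z_2,z_4)}{d(z_1,z_4)d(z_2,z_3)}.$$
It is \emph{$\theta$-\qs} if
$d(fx,fy)/d(fx,fz)\le\theta(d(x,y)/d(x,z))$ whenever $x\ne z$. Two metrics
on a set are \emph{\qs ally equivalent} if the identity map is \qs. We need
four standard facts (cf.\ \cite{Vai}).

(1) Both classes of maps are closed under composition and inversion, with
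control of the distortion. For a single map between bounded spaces the two
notions agree.

(2) Suppose that an $\eta$-\qm\ map $f$ between spaces of diameter at most
$1$ sends some $t$-separated triple to a $t$-separated triple. Then $f$ has a
modulus of continuity depending only on $\eta$ and $t$. Indeed, if
$d(u,v)\le t/4$, take $a,b$ in the triple at distance at least $t/2$ from
$u$. The cross-ratio $[u,a,v,b]$ gives $d(fu,fv)\le\eta(8d(u,v)/t^2)/t$.

(3) Let $h\colon Z\to Z$ be $\eta$-\qm, $A\sub Z$, and $w\in Z$. If
$\dist(w,A)$ and $\dist(hw,hA)$ are at least $t\diam Z$, then $h|_A$ is
$\theta$-\qs\ with $\theta(s)=\eta(s/t)/t$. To see this, consider
$[x,w,y,z]$.

(4) Let $K$ be a compact metric space with more than one point, and let
$\mathcal M(K,\theta)$ be the set of metrics $\rho$ on $K$ of diameter $1$
for which the identity $(K,d)\to(K,\rho)$ is $\theta$-\qs. Such metrics
satisfy
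\begin{equation}\label{moduli}
\frac1{2\theta(\diam K/d(x,y))}\le\rho(x,y)\le
\theta\Big(\frac{2d(x,y)}{\diam K}\Big)\qquad(x\ne y).
\end{equation}
Hence $\mathcal M(K,\theta)$ is compact under uniform convergence.

\medskip
Let $Z$ be a compact metric space. It is \emph{perfect} if it has no isolated
points, and \emph{$\lambda$-uniformly perfect} if
$\bar B(x,r)\setminus B(x,r/\lambda)\neq\emptyset$ for all $x\in Z$ and
$0<r\le\diam Z$. An action $G\acts Z$ is \emph{$\eta$-\qm} if all $g\in G$
are, and \emph{uniformly \qm} if this holds for some $\eta$. It is
\emph{$\delta$-cocompact on triples} if each triple of distinct points has a
$\delta$-separated image under $G$. Cocompactness on triples means that this
holds for some $\delta>0$.

\begin{definition}
A point $x\in Z$ is \emph{conical} if there are $g_k\in G$ and $q\in Z$ such
that $g_k\to q$ locally uniformly on $Z\setminus\{x\}$, while $g_kx$
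converges to a point other than $q$. We call $(g_k,q)$ \emph{conical data}
for $x$, and we denote the set of non-conical points by $N$.
\end{definition}

For the rest of this section $Z$ is infinite and $G\acts Z$ is $\eta$-\qm.

\begin{lemma}\label{allconical}
If $Z$ is perfect and the action is cocompact on triples, then
$N=\emptyset$.
\end{lemma}

\begin{proof}
Given $x$, choose $y\ne x$ and $x_k\to x$ with $x_k\ne x,y$. After passing to
a subsequence, there are $g_k$ such that $g_k(x,x_k,y)$ converges to a triple
$(a,b,q)$ of distinct points. We have $[x,z,x_k,y]\to0$ uniformly for $z$
outside any neighborhood of $x$. As $d(g_kx,g_kx_k)$ is bounded below,
$d(g_kz,g_ky)\to0$ uniformly for such $z$.
\end{proof}

\begin{lemma}\label{blowdown}
Let $(g_k,q)$ be conical data for $x$, and let $K\sub Z\setminus\{q\}$ be
compact with more than one point. Then $g_k^{-1}\to x$ uniformly on $K$. If
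$\rho$ is a metric on a neighborhood of $x$ that is \qs ally equivalent to
$d$, then for large $k$ the maps $g_k^{-1}|_K$ are uniformly \qs\ from $d$ to
$\rho$, and
$$g_k^{-1}K\sub \bar B_\rho(x,L\diam_\rho g_k^{-1}K)$$
with $L$ independent of $k$.
\end{lemma}

\begin{proof}
If $W$ is a neighborhood of $x$, then $g_k(Z\setminus W)$ misses $K$ for
large $k$. This proves the first claim. Enlarge $K$ to a compact set
$K'\sub Z\setminus\{q\}$ containing $g_kx$ for all large $k$, and fix
$y\ne x$. By (3) with $w=g_ky$, the maps $g_k^{-1}|_{K'}$ are uniformly \qs\
for large $k$. They remain so when the target carries the metric $\rho$. The
inclusion follows by applying this to $(u,g_kx,v)$, where $u,v\in K$ are
fixed and distinct.
\end{proof}

\begin{lemma}\label{opendim}
If the conical points are dense and $\topdim Z\ge n\ge1$, then each nonempty
open subset of $Z$ contains a compact set of topological dimension at least
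$n$.
\end{lemma}

\begin{proof}
Let $(g_k,q)$ be conical data for a point of the open set. By the countable
sum theorem, one of the sets $Z\setminus B(q,1/j)$ has dimension at least
$n$. Apply $g_k^{-1}$ with $k$ large.
\end{proof}

\begin{lemma}\label{equivariant}
Let $G\acts Z$ be cocompact on triples, and let $G\acts Z'$ be another
uniformly \qm\ action. Then every equivariant homeomorphism
$\psi\colon Z\to Z'$ is \qm.
\end{lemma}

\begin{proof}
We must show that the cross-ratios of the images of a sequence of four-tuples
are bounded, or tend to $0$, if the original cross-ratios have the same
property. Using $G$ we may assume that $(z_2,z_3,z_4)$, and hence its image,
is uniformly separated. The two cross-ratios are then comparable to
$d(z_1,z_3)/d(z_1,z_4)$ and $d(\psi z_1,\psi z_3)/d(\psi z_1,\psi z_4)$, and
the claim follows from the uniform continuity of $\psi$ and $\psi^{-1}$.
\end{proof}

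\section{Metrics of finite Hausdorff measure}\label{sec:finite}

In this section we convert a bound on the dimension into a bound on the
measure. The principle is that a gain in the packing sums at all locations
and scales raises the dimension. Related arguments appear in the work of
Bishop and Jones \cite{BJ}, Furstenberg \cite{Fur}, and Azzam \cite{Azz}.

\begin{lemma}\label{cantor}
Let $s,c>0$, and let $\mathcal F$ be a nonempty family of pairs $(A,r)$,
where $r>0$ and $A\sub Z$ is a nonempty compact set with $\diam A\le4r$.
Suppose that for each $(A,r)\in\mathcal F$ there are finitely many
$(A_i,r_i)\in\mathcal F$ with
$$A_i\sub A,\quad r_i\le r/2,\quad \dist(A_i,A_j)\ge cr\ \ (i\ne j),\quad
\sum r_i^s\ge r^s.$$
Then $\Hm^s(Z)>0$.
\end{lemma}

\begin{proof}
Iterating the hypothesis gives a tree with root $(A_0,r_0)$. Give the root
mass $1$, and divide the mass of each vertex among its children in proportion
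to $r_i^s$. A vertex $(A,r)$ then has mass at most $(r/r_0)^s$. Each infinite
branch determines a point of $Z$, and distinct branches determine distinct
points. So we get a probability measure $\mu$ on $Z$ without atoms. If a
closed set $E$ contains at least two of these points, let $(A,r)$ be the last
vertex common to all branches ending in $E$. Then $\diam E\ge cr$, and so
$\mu(E)\le(\diam E/cr_0)^s$. The mass distribution principle applies.
\end{proof}

\begin{proposition}\label{finite}
Let $G\acts Z$ be an $\eta$-\qm\ action on an infinite compact metric space.
Suppose that the conical points are dense and that $\hdim Z\le n$, where
$n\ge1$. Then there are a nonempty open set $U\sub Z$ and a metric $\rho$ on
$\bar U$, \qs ally equivalent to $d$, such that
$$\Hm^n_\rho(U\setminus N)\le1 .$$
If $\eta(t)\le Ct^\alpha$ for $t\le1$, then $\rho\le C'd^\alpha$. If $G$
preserves cross-ratios, then $\rho$ and $d$ have the same cross-ratios.
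\end{proposition}

\begin{proof}
By Lemma~\ref{blowdown}, $Z$ is perfect and the action is nontrivial. Choose
$g_*\in G$ and a nonempty open set $O$ with $\bar O\cap g_*\bar O=\emptyset$,
and a nonempty open set $U$ with $K:=\bar U\sub O$. Consider the semigroup
$$\Sigma=\{h\in G: hO\sub K\}.$$
If $w\notin O$ and $h\in\Sigma$, then $h^{-1}w\notin O$. So by (3) there is
$\theta$ such that all $h\in\Sigma$ are $\theta$-\qs\ on $K$.

Let $(g_k,q)$ be conical data for a point $x\in U$. There is $j\in\{1,g_*\}$
with $q\notin j\bar O$, and then $g_k^{-1}j\in\Sigma$ for large $k$. Thus
$\Sigma\ne\emptyset$. Moreover, for any $\rho\in\mathcal M(K,\theta)$,
Lemma~\ref{blowdown} shows that $x$ lies in one of the sets $R_L$, $L\in\N$,
where $R_L$ consists of all $x\in U$ for which there are arbitrarily small
sets $hK$, $h\in\Sigma$, with
\begin{equation}\label{radial}
hK\sub\bar B_\rho(x,L\diam_\rho hK).
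\end{equation}

For $h\in\Sigma$ and $u,v\in K$ put $d_h(u,v)=d(hu,hv)/\diam hK$. Let
$\mathcal D$ be the closure of $\{d_h:h\in\Sigma\}$ in
$\mathcal M(K,\theta)$. The last two assertions of the proposition hold for
every $\rho\in\mathcal D$; for the first of them use \eqref{moduli} and the
formula for $\theta$ in (3). By a \emph{$\rho$-packing} we mean a finite
family of disjoint sets $h_iK$, $h_i\in\Sigma$, of $\rho$-diameter less than
$1/2$.

\smallskip\noindent\emph{Step 1: For each $s\ge n$ there is
$\rho\in\mathcal D$ such that}
\begin{equation}\label{packing}
\sum(\diam_\rho h_iK)^s\le1\quad\text{for all $\rho$-packings.}
\end{equation}
Suppose this fails for some $s>n$. Each $\rho\in\mathcal D$ then has a
packing with sum greater than $1$, and the same packing works for all nearby
metrics. By compactness finitely many packings suffice, and there is $c>0$
such that their members are at mutual distance at least $c$ in every metric
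of $\mathcal D$. Given $h\in\Sigma$, take the packing $\{h_iK\}$ that works
for $d_h$. The sets $hh_iK\sub hK$ show that the family of pairs
$(hK,\diam hK)$ satisfies the hypothesis of Lemma~\ref{cantor}. This
contradicts $\hdim Z<s$. For $s=n$ take a subsequential limit, as
$s\downarrow n$, of the metrics just found. We fix this limit $\rho$.

\smallskip\noindent\emph{Step 2: $\Hm^n_\rho(\bigcup_LR_L)\le1$.}
All distances now refer to $\rho$. Fix $\tau\in(0,1/2)$, and let
$\mathcal V$ consist of the sets $hK$, $h\in\Sigma$, of diameter less than
$\tau$. As in the Vitali covering theorem, select
$A_1,A_2,\ldots\in\mathcal V$ for as long as possible, so that $A_i$ misses
its predecessors and $\diam A_i$ exceeds half the supremum of the diameters
of all members of $\mathcal V$ that miss them. By \eqref{packing},
$\sum(\diam A_i)^n\le1$.

Let $x\in R_L\setminus\bigcup A_i$ and $m\in\N$. There is $A\in\mathcal V$ as
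in \eqref{radial} that misses all $A_i$ with $i\le m$. It must meet some
$A_i$, for otherwise the selection would never stop and all selected sets
would have diameter greater than $\frac12\diam A$. For the first such $i$ we
have $i>m$ and $\diam A<2\diam A_i$, so that $\dist(x,A_i)\le2L\diam A_i$.
Hence $R_L\setminus\bigcup A_i$ is covered by sets of diameter at most
$(4L+1)\diam A_i$, $i>m$. Letting $m\to\infty$ we see that it is
$\Hm^n$-null. So the sets $A_i$ cover $\bigcup_LR_L$ up to a null set, and we
let $\tau\to0$.
\end{proof}

\section{Stable values and bi-Lipschitz pieces}\label{sec:piece}

A point $y$ is a \emph{stable value} of a continuous map $f\colon X\to\R^n$
if it is attained by all continuous maps uniformly close enough to $f$. Let
$X$ be a compact metrizable space with $\topdim X\ge n\ge1$. By the theorem
on partitions \cite[Theorem 1.7.9]{Eng} there are pairs
$(A_1,B_1),\dots,(A_n,B_n)$ of disjoint closed sets such that any closed sets
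$L_1,\dots,L_n$, with $L_i$ separating $A_i$ from $B_i$, have a common point.
Fix such pairs. For a metric $\rho$ inducing the topology of $X$ put
$b(\rho)=\min_i\dist_\rho(A_i,B_i)>0$.

\begin{lemma}\label{cube}
Every point of $(0,b(\rho))^n$ is a stable value of the map $f$ with
coordinates $f_i=\dist_\rho(\cdot,A_i)$. Moreover,
$\Hm^n_\rho(X)\ge b(\rho)^n$.
\end{lemma}

\begin{proof}
If $y$ lies in this cube and $g$ is close to $f$, then $\{g_i=y_i\}$
separates $A_i$ from $B_i$. For the second claim, note that $f$ maps a set of
diameter $t$ into a cube of side $t$.
\end{proof}

The next proposition was proved by David and Le Donne \cite{DL} under a lower
density assumption. They used a theorem of Bate \cite{Bate}, from which that
assumption was later removed by Bate and Weigt \cite{BW}. We give a direct
proof. Its last step is modeled on the maximal function argument of Ambrosio
and Kirchheim \cite{AK}.

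\begin{proposition}\label{piece}
Let $X$ be a compact metric space with $\topdim X\ge n\ge1$ and
$\Hm^n(X)<\infty$. Then there are a compact set $E\sub X$ and a bi-Lipschitz
map $f\colon E\to\R^n$ with $|f(E)|>0$.
\end{proposition}

\begin{proof}
We use Eilenberg's inequality \cite[2.10.25]{Fed}: if $\phi$ is an
$L$-Lipschitz map from a metric space $A$ to $\R^m$ or $\Sph^m$, $m\le n$,
then
$$\int^*\Hm^{n-m}(\phi^{-1}(v))\,d\Hm^m(v)\le C(n)L^m\Hm^n(A).$$
Let $f$ be the map of Lemma~\ref{cube}. The case $m=n$ shows that almost all
its fibers are finite.

\smallskip\noindent\emph{Step 1: Localization.}
Let $y$ be a stable value with finite fiber $\{x_1,\dots,x_l\}$. Choose
disjoint neighborhoods $Y_i$ of the $x_i$ among the closures of the sets in a
fixed countable base. Then $y$ is a stable value of some $f|_{Y_i}$.
Otherwise take $g_i\colon Y_i\to\R^n\setminus\{y\}$ close to $f$, and cutoff
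functions $\chi_i$ supported in the interior of $Y_i$ and equal to $1$ near
$x_i$. Since $|f-y|$ is bounded below where no $\chi_i$ equals $1$, the map
$f+\sum\chi_i(g_i-f)$ would omit $y$.

By countability there are a compact set $Y\sub X$ and $r>0$ such that the
following holds for all $y$ in a set $F_0$ of positive outer measure: the
fiber of $f|_Y$ over $y$ is a single point, and $y$ is attained by every
continuous $g\colon Y\to\R^n$ with $\sup_Y|g-f|<3r$. Choose $y_0\in F_0$ so
that $F_0\cap B(y_0,r)$ has positive outer measure. From now on $f$ means
$f|_Y$. The set
$$F=\{y\in B(y_0,r): f^{-1}(y)\text{ is a single point }\sigma(y)\}$$
has positive measure. Since $Y$ is compact, $F$ is a Borel set and $\sigma$
is continuous.

\smallskip\noindent\emph{Step 2: For distinct $y,z\in F$ we have}
\begin{equation}\label{segment}
d(\sigma(y),\sigma(z))\le\Hm^1(f^{-1}([y,z])).
\end{equation}
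It suffices to show that $\sigma(y)$ and $\sigma(z)$ lie in one component of
$f^{-1}([y,z])$. If not, this set is the union of disjoint compact sets
$P\ni\sigma(y)$ and $P'\ni\sigma(z)$. Let $\ell$ be the line through $y$ and
$z$. Add to $P$ the preimage of the ray in $\ell$ that starts at $y$ and
points away from $z$, and enlarge $P'$ in the same way at $z$. The new sets
are compact and disjoint, and they cover $f^{-1}(\ell)$. Let
$\chi\colon Y\to[-1,1]$ be continuous, equal to $-1$ on $P$ and to $1$ on
$P'$. Then $g=f+\chi\cdot(z-y)$ omits the midpoint $w$ of $[y,z]$. So
$g+y_0-w$ omits $y_0$, although its distance from $f$ is less than $3r$. This
is a contradiction.

\smallskip\noindent\emph{Step 3: Averaging.}
Let $\nu$ be the push-forward of $\Hm^n|_Y$ under $f$. The maximal function
$M(y)=\sup_{t>0}t^{-n}\nu(\bar B(y,t))$ is finite almost everywhere. Fix
$y\in F$ and $t>0$. On the set $\{2^{-j-1}t<|f-y|\le2^{-j}t\}$ the map
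$(f-y)/|f-y|$ is $C2^j/t$-Lipschitz. Applying Eilenberg's inequality with
$m=n-1$ and summing over $j\ge0$, we get
$$\int^*_{\Sph^{n-1}}\Hm^1(f^{-1}([y,y+tv]))\,d\Hm^{n-1}(v)\le CtM(y).$$
Together with \eqref{segment} this gives, in polar coordinates,
\begin{equation}\label{average}
\int_{F\cap B(y,t)}d(\sigma(y),\sigma(z))\,dz\le Ct^{n+1}M(y).
\end{equation}
By the density theorem there is a compact set $F'\sub F$ with $|F'|>0$ on
which $M$ is bounded, and such that $|F\cap B(y,t)|\ge\frac12|B(y,t)|$ for
$y\in F'$ and $t\le\diam F'$. Let $y,y'\in F'$ and $t=|y-y'|>0$. Average the
inequality
$$d(\sigma(y),\sigma(y'))\le d(\sigma(y),\sigma(z))+d(\sigma(y'),\sigma(z))$$
over $z\in F\cap B(y,t)\sub B(y',2t)$. By \eqref{average} the result is at
most $C't$. So $\sigma$ is Lipschitz on $F'$, and we take $E=\sigma(F')$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:main}

The following criterion will be used for all three theorems.

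\begin{proposition}\label{criterion}
Let $G\acts Z$ be a uniformly \qm\ action on a compact metric space with
$\topdim Z\ge n\ge1$, and suppose that the conical points are dense. Let $U$
be a nonempty open set, and let $\rho$ be a metric on $\bar U$, \qs ally
equivalent to $d$, with
$$\Hm^n_\rho(U)<\infty\quad\text{and}\quad\Hm^n_\rho(U\cap N)=0.$$
Then $G\acts Z$ is \qs ally conjugate to a M\"obius action on $\Sph^n$.
\end{proposition}

\begin{proof}
\emph{Step 1: Some open subset of $Z$ is \qs\ to a ball in $\R^n$.}
By Lemma~\ref{opendim} and Proposition~\ref{piece} there are a compact set
$E\sub U$ and a bi-Lipschitz map $f\colon(E,\rho)\to\R^n$ with $|f(E)|>0$.
Shrinking $E$, we may assume that $E\cap N=\emptyset$. Extend $f$ to a
Lipschitz map on $(\bar U,\rho)$. By the density theorem for Hausdorff
measures \cite[2.10.19(4)]{Fed}, almost every $x\in E$ satisfies
\begin{equation}\label{density}
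\Hm^n_\rho\big(\bar B_\rho(x,r)\cap U\setminus E\big)=o(r^n)
\quad\text{as }r\to0 .
\end{equation}
Fix such a point, with conical data $(g_k,q)$, and a nonempty open set $W$
with $q\notin\bar W$. For large $k$ put $h_k=g_k^{-1}|_{\bar W}$,
$r_k=\diam_\rho h_k\bar W$, $E_k=h_k^{-1}(E)$, and
$$\rho_k(u,v)=\frac{\rho(h_ku,h_kv)}{r_k},\qquad
\phi_k(u)=\frac{f(h_ku)-f(x)}{r_k}\qquad(u,v\in\bar W).$$
By Lemma~\ref{blowdown} the metrics $\rho_k$ lie in a fixed set
$\mathcal M(\bar W,\theta)$, and the maps $\phi_k$ are uniformly bounded.
With respect to $\rho_k$ they are uniformly Lipschitz on $\bar W$ and
uniformly bi-Lipschitz on $E_k$. Along a subsequence,
$\rho_k\to\rho_\infty\in\mathcal M(\bar W,\theta)$ and $\phi_k\to\phi$
uniformly.

Lemma~\ref{blowdown} and \eqref{density} give
$\Hm^n_{\rho_k}(\bar W\setminus E_k)\to0$. On the other hand, if $V\sub W$ is
nonempty and open, then $\liminf\Hm^n_{\rho_k}(V)>0$ by Lemmas~\ref{opendim}
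and \ref{cube}, because $b(\rho_k)\to b(\rho_\infty)>0$. So $V$ meets $E_k$
for all large $k$. Hence every point of $\bar W$ is a limit of points of
$E_k$, and $\phi$ is bi-Lipschitz on $(\bar W,\rho_\infty)$. The set
$\phi(W)\sub\R^n$ has topological dimension $n$, and so it contains an open
ball \cite[Theorem 1.8.10]{Eng}. The preimage $V_0$ of this ball is open in
$Z$, and $\phi$ is \qs\ on $(V_0,d)$.

\smallskip\noindent\emph{Step 2: $Z$ is \qs\ to $\Sph^n$.}
Let $(g'_k,q')$ be conical data for a point of $V_0$. The open sets $g'_kV_0$
eventually contain each compact subset of $Z\setminus\{q'\}$. In particular,
$Z\setminus\{q'\}$ is an $n$-manifold. The maps
$\phi\circ(g'_k)^{-1}\colon g'_kV_0\to\R^n\sub\Sph^n$ are uniformly \qm.
Compose them with M\"obius transformations so that they all agree on a fixed
triple. By (2) and the Arzel\`a--Ascoli argument of \cite[Lemma 2.1]{BK},
they subconverge to a \qm\ embedding $\psi\colon Z\to\Sph^n$. The set
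$\psi(Z\setminus\{q'\})$ is closed in the connected space
$\Sph^n\setminus\{\psi(q')\}$, and it is open by invariance of domain. Thus
$\psi$ is a \qs\ homeomorphism. We use it to regard $G$ as a uniformly \qm\
group on $\Sph^n$.

\smallskip\noindent\emph{Step 3: The case $n\ge2$.}
Semmes \cite{Sem} proved that for $n\ge2$ a \qs\ map between compact subsets
of $\R^n$ has null image if and only if it has null domain. Applied to
$\psi\circ(f|_E)^{-1}$, this shows that the set $\psi(E)$ of conical points
has positive measure. (This is obvious when $N$ is countable.) By a theorem
of Tukia \cite[Theorems F and G]{Tuk}, a uniformly quasiconformal group on
$\Sph^n$ with a set of conical points of positive measure is quasiconformally,
and hence \qs ally, conjugate to a M\"obius group.

\smallskip\noindent\emph{Step 4: The case $n=1$.}
By theorems of Hinkkanen and Markovic (see \cite{Mar}), every uniformly \qm\
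group of orientation preserving homeomorphisms of $\Sph^1$ is \qs ally
conjugate to a M\"obius group. So we may assume that the orientation
preserving subgroup $G^+$ acts by M\"obius transformations. Suppose there is
$g_0\in G\setminus G^+$. By Bonsante and Schlenker \cite{BS}, each \qs\
homeomorphism $g$ of $\Sph^1$ extends uniquely to a quasiconformal area
preserving diffeomorphism $\hat g$ of $\Hyp^2$ with minimal graph (compose
with a reflection if $g$ reverses orientation). By uniqueness, the extension
commutes with inversion and with composition by isometries on either side. If
$g,g'\in G\setminus G^+$ and $\gamma=gg'$, then $g=\gamma(g')^{-1}$, and so
$\hat g\hat g'=\hat\gamma$. Thus $g\mapsto\hat g$ defines an action of $G$.
If $m$ is the hyperbolic metric tensor, this action preserves
$m+\hat g_0^*m$. A quasiconformal map of the disk that uniformizes this
metric gives the required conjugacy on the boundary.
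\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma~\ref{allconical} the set $N$ is countable in either case. Nonempty
open subsets of $Z$ are uncountable, so the conical points are dense. The
metric given by Proposition~\ref{finite} satisfies the hypotheses of
Proposition~\ref{criterion}.
\end{proof}

The same argument tolerates more non-conical points when the distortion or
the measure is under better control.

\begin{theorem}\label{general}
Let $G\acts Z$ be an $\eta$-\qm\ action on a compact metric space with
$\topdim Z=\hdim Z=n\ge1$, and suppose that the conical points are dense.
The conclusion of Theorem~\ref{main} holds in each of the following cases:
\begin{itemize}
\item[(i)] for some $C,\alpha>0$ we have $\eta(t)\le Ct^\alpha$ for $t\le1$,
and $\Hm^{\alpha n}(N)=0$;
\item[(ii)] $\Hm^n(Z)<\infty$ and $\Hm^n(N)=0$.
\end{itemize}
\end{theorem}

\begin{proof}
In case (i) the metric of Proposition~\ref{finite} satisfies
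$\rho\le C'd^\alpha$, so that $\Hm^n_\rho(U\cap N)=0$. In case (ii) take
$U=Z$ and $\rho=d$. Now apply Proposition~\ref{criterion}.
\end{proof}

\section{Limits of cocompact actions}\label{sec:limits}

Fix $n,\eta,\delta,\lambda$. We call an action $G\acts Z$ \emph{admissible}
if $Z$ is compact and $\lambda$-uniformly perfect with $\diam Z=1$, and the
action is $\eta$-\qm\ and $\delta$-cocompact on triples. For $x\in Z$ and
$0<r\le1$ put
$$d_{x,r}(u,v)=\frac{r\,d(u,v)}{(r+d(x,u))(r+d(x,v))}\le1 .$$
Directly from the definition we have
\begin{align}
d_{x,r}(u,v)&\le d(u,v)/r &&\text{for all }u,v,\label{za}\\
d_{x,r}(u,v)&\ge d(u,v)/4r &&\text{if }u,v\in\bar B(x,r),\label{zb}\\
d_{x,r}(u,v)&\ge1/6 &&\text{if }u\in\bar B(x,r),\ d(u,v)\ge r,\label{zc}\\
d_{x,r}(u,v)&\le2/L &&\text{if }u,v\notin B(x,Lr).\label{zd}
\end{align}

\begin{lemma}\label{zoom}
There is a homeomorphism $\omega$ of $[0,\infty)$ such that for every
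admissible action and all $x,r$ some $g\in G$ satisfies
\begin{equation}\label{zoomeq}
\omega^{-1}(d_{x,r}(u,v))\le d(gu,gv)\le\omega(d_{x,r}(u,v))
\quad\text{for all }u,v\in Z.
\end{equation}
\end{lemma}

We call such an element an \emph{$(x,r)$-zoom}. It magnifies $B(x,r)$ to unit
size and collapses what is far away from this ball.

\begin{proof}
The function $d_{x,r}$ has the same cross-ratios as $d$. There is a metric
between $d_{x,r}/4$ and $d_{x,r}$ by the proof of \cite[Lemma 2.2]{BK}, which
applies to bounded spaces as well. By uniform perfectness $\bar B(x,r)$
contains an $r/(2\lambda^2)$-separated triple. Let $g$ map it to a
$\delta$-separated triple. In view of \eqref{zb}, fact (2) applies to $g$ and
$g^{-1}$.
\end{proof}

\begin{lemma}\label{thinball}
Let $Z$ be compact, $\hdim Z<s$, and $0<c\le1$. There are $x\in Z$ and
$r\in(0,1]$ such that, for all $t\in[c,1]$, each $tr$-separated subset of
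$\bar B(x,r)$ has fewer than $(5/t)^s$ points.
\end{lemma}

\begin{proof}
Otherwise each ball $\bar B(x,r)$ contains, for some $t\in[c,1]$, a
$tr$-separated set $\{x_i\}$ with at least $(5/t)^s$ points. Apply
Lemma~\ref{cantor}, with constant $c/5$, to the pairs $(\bar B(x,2r),r)$ and
their children $(\bar B(x_i,2tr/5),tr/5)$. This gives $\Hm^s(Z)>0$, which is
impossible.
\end{proof}

\begin{lemma}\label{doubling}
If $G\acts Z$ is admissible and $\hdim Z<n+1$, then the cardinality of a
$tr$-separated subset of a ball $\bar B(x,r)$, $r\le1$, is bounded in terms of
$t$ and the fixed data.
\end{lemma}

\begin{proof}
Using a zoom and \eqref{zb}, it suffices to bound the cardinality of a
$\beta$-separated set $P\sub Z$ in terms of $\beta$. Choose $L\ge1$ with
$\omega(2/L)<\beta$ and $c:=\omega^{-1}(\beta)/L\le1$. Take $x,r$ from
Lemma~\ref{thinball} with $s=n+1$, and let $g$ be an $(x,r/L)$-zoom. The set
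$g^{-1}P$ is $cr$-separated by \eqref{za}, and at most one of its points lies
outside $B(x,r)$ by \eqref{zd}. Hence $\#P\le1+(5/c)^{n+1}$.
\end{proof}

Now let $G_k\acts Z_k$ be admissible actions with
\begin{equation}\label{sequence}
\topdim Z_k=n,\qquad\hdim Z_k<n+1/k .
\end{equation}
We replace $G_k$ by the closure of its image in the homeomorphism group of
$Z_k$, and we pass to subsequences freely. By Lemma~\ref{doubling} and
Gromov's compactness theorem, we may assume that the $Z_k$ lie in a compact
metric space $M$ and converge in the Hausdorff distance to a compact set
$Z_\infty$. We arrange that all these sets are disjoint. Let
$p_k\colon Z_k\to Z_\infty$ be a nearest point map.

The limit of the groups is formed as in equivariant Gromov--Hausdorff
convergence (cf.\ \cite{FY}). Identify a homeomorphism with its graph, which
is a point in the compact space of nonempty closed subsets of $M\times M$. We
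may assume that the closures of the sets $G_k$ converge in the Hausdorff
distance of this space. Let $H$ consist of the homeomorphisms of $Z_\infty$
whose graphs lie in the limit, and consider the metric space
$$\G=H\cup\bigcup_kG_k.$$
If $g_j\to g$ in $\G$ and $z_j\to z$, with $z_j$ in the domain of $g_j$, then
$g_jz_j\to gz$. It follows that $H$ is a group of $\eta$-\qm\ maps, and that
inversion and multiplication (where defined) are continuous on $\G$. Each
element of $H$ is the limit of a sequence $g_k\in G_k$.

Let $\G(t)$ be the set of $g\in\G$ that map some $t$-separated triple to a
$t$-separated triple. By (2) and the Arzel\`a--Ascoli theorem $\G(t)$ is
compact. The interiors of these sets exhaust $\G$, so $\G$ is locally
compact. Approximating triples in $Z_\infty$ by triples in $Z_k$, we see that
$H\acts Z_\infty$ is admissible.

In general the topological dimension can drop in a Hausdorff limit.
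Self-similarity prevents this here. The argument adapts one of Buyalo and
Lebedeva \cite{BL}.

\begin{lemma}\label{nodrop}
$\topdim Z_\infty\ge n$.
\end{lemma}

\begin{proof}
An \emph{$a$-chain} is a finite sequence with consecutive distances at most
$a$. An \emph{$(a,b)$-coloring} of a set is a coloring with $n$ colors in
which all monochromatic $a$-chains have diameter at most $b$. By Ostrand's
theorem (see \cite{Eng}), a compact metric space has dimension at most $n-1$
if and only if for each $b>0$ it has an $(a,b)$-coloring for some $a>0$.

Suppose that $A$ has an $(a,b)$-coloring and $A'$ has an $(a',b')$-coloring,
where $b'+2a'\le a$. Using the first on $A$ and the second on
$A'\setminus A$, we obtain an $(a',b+2a)$-coloring of $A\cup A'$. Indeed, in
a monochromatic $a'$-chain each run of points outside $A$ has diameter at
most $b'$. So the points in $A$, if there are any, form an $a$-chain, and all
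other points are within $a$ of them.

Assume that $\topdim Z_\infty\le n-1$. Pull colorings of $Z_\infty$ back by
$p_k$, and then by zooms. By \eqref{za}, \eqref{zb}, and \eqref{zoomeq}, for
each $b\in(0,1]$ there are $a(b)\in(0,b]$ and $k(b)$ such that for
$k\ge k(b)$ every ball $\bar B(x,r)\sub Z_k$, $r\le 1$, has an
$(a(b)r,br)$-coloring.

By Lemma~\ref{doubling} there is $m$, independent of $k$ and $r\le1/4$, such
that a maximal $r$-separated subset of $Z_k$ splits into $m$ sets that are
$4r$-separated. Put $b_1=1$, $a_i=a(b_i)$, and $b_{i+1}=a_i/3$, and fix
$k\ge\max_{i\le m}k(b_i)$. Let $Y_i$ be the union of the closed $r$-balls
centered at the points of the $i$th set. These balls are at mutual distance
at least $2r$, so $Y_i$ has an $(a_ir,b_ir)$-coloring. By induction,
$Z_k=Y_1\cup\dots\cup Y_m$ has an $(a_mr,2mr)$-coloring. As $r$ is arbitrary,
$\topdim Z_k\le n-1$, a contradiction.
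\end{proof}

\begin{proposition}\label{limit}
The action $H\acts Z_\infty$ is \qs ally conjugate to a M\"obius action on
$\Sph^n$.
\end{proposition}

\begin{proof}
Take $x_k,r_k$ from Lemma~\ref{thinball}, applied to $Z_k$ with $s=n+1/k$ and
$c=1/k$. Let $g_k$ be an $(x_k,r_k)$-zoom, and assume that
$y_k=g_kx_k\to y$. By \eqref{zc}, $g_k^{-1}$ maps the ball
$B(y_k,\beta)\sub Z_k$ into $\bar B(x_k,r_k)$, where
$\beta=\omega^{-1}(1/6)$. On $B(y_k,\beta)$ the metric
$$\rho_k(u,v)=d(g_k^{-1}u,g_k^{-1}v)/r_k$$
satisfies $\omega^{-1}(d)\le\rho_k\le4\omega(d)$. Let
$U=B(y,\beta/2)\sub Z_\infty$. By the Arzel\`a--Ascoli argument the $\rho_k$
subconverge to a metric $\rho$ on $\bar U$. The identity
$(\bar U,d)\to(\bar U,\rho)$ is $\eta$-\qm, and hence \qs.

By the choice of $x_k$ and $r_k$, a subset of $\bar U$ whose mutual
$\rho$-distances exceed $t\in(0,1]$ has at most $(5/t)^n$ points. Hence
$\Hm^n_\rho(\bar U)\le10^n$. By Lemmas~\ref{allconical} and \ref{nodrop} we
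can apply Proposition~\ref{criterion}.
\end{proof}

\section{Proof of Theorem \ref{gap}}\label{sec:gap}

If the theorem is false, there are admissible actions $G_k\acts Z_k$ that
satisfy \eqref{sequence} and violate its conclusion. This remains so after
replacing $G_k$ by the closure of its image. We keep the notation of
Section~\ref{sec:limits}. By Proposition~\ref{limit} we may identify
$Z_\infty$ with $\Sph^n$, and $H$ with a closed group of isometries acting
cocompactly on $\Hyp^{n+1}$. Let $e$ be the identity of $H$. The sets
$p_k(Z_k)$ become dense in $\Sph^n$, and
\begin{equation}\label{approx}
\sup_{z\in Z_k}|p_k(g_kz)-h(p_kz)|\to0\quad\text{if }G_k\ni g_k\to h\in H.
\end{equation}

\begin{lemma}\label{generate}
For small $t\in(0,\delta)$ the compact symmetric set $\CC=\G(t)$ has the
following properties for all $k$.
\begin{itemize}
\item[(i)] It contains every $(x,r)$-zoom in $G_k$ with $r\ge1/2$.
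\item[(ii)] It contains $g'g^{-1}$ if $g\in G_k$ is an $(x,r)$-zoom and
$g'\in G_k$ is an $(x,r/2)$-zoom.
\item[(iii)] The set $\CC\cap G_k$ generates $G_k$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $T$ be a $\delta$-separated triple in $Z_k$. We get (i) and (ii) by
estimating the image of $T$ with \eqref{zoomeq}, since $d_{x,r}\ge d/8$ for
$r\ge1/2$, and $d_{x,r/2}\ge d_{x,r}/2$. So every zoom is a product of
elements of $\CC$. Given $g\in G_k$, write $g^{-1}T=\{x,y,z\}$, where
$r=d(x,y)$ is the smallest of the three distances. If $g'$ is an
$(x,r)$-zoom, then $g'g^{-1}T$ is $\omega^{-1}(1/6)$-separated by
\eqref{zc}. So $g'g^{-1}\in\CC$ if $t$ is small.
\end{proof}

Note that $\CC$ is a neighborhood of all identity elements in $\G$. The next
proof magnifies a small subgroup until it becomes visible in the limit, an
idea familiar from the study of isometry groups of limit spaces \cite{CC}.

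\begin{lemma}\label{nss}
There is an open neighborhood $V$ of $e$ in $\G$ that contains no nontrivial
subgroup of $G_k$ when $k$ is large.
\end{lemma}

\begin{proof}
Since $H$ is a Lie group, some compact neighborhood $W$ of $e$ in $\G$
contains no nontrivial subgroup of $H$. By continuity and the compactness of
$\CC$, there is an open neighborhood $V\sub W$ of $e$ such that
$cvc^{-1}\in W$ whenever $c\in\CC$ and $v\in V$ lie in the same $G_k$.

Suppose that $F\sub V$ is a nontrivial subgroup of $G_k$. Choose $f\in F$ and
$x\in Z_k$ with $fx\ne x$. Let $g_0=1$, and let $g_j$ be an $(x,2^{-j})$-zoom
for $j\ge1$. Take $u_j$ with $2^{-j}/\lambda\le d(x,u_j)\le2^{-j}$. Then
$d(g_jx,g_ju_j)$ is bounded below by \eqref{zb}, while
$d(g_jfx,g_jfu_j)\to0$ by \eqref{zd}. So the elements $g_jfg_j^{-1}$ do not
stay in a compact set, and there is a first $j$ for which
$F_k:=g_jFg_j^{-1}\not\sub V$. Since $g_jg_{j-1}^{-1}\in\CC$, we have
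$F_k\sub W$.

If this happens for infinitely many $k$, the closures of the $F_k$
subconverge in the Hausdorff distance to a subgroup of $H$ contained in $W$
but not in $V$. This contradicts the choice of $W$.
\end{proof}

\begin{lemma}\label{discrete}
For large $k$ the group $G_k$ is discrete.
\end{lemma}

\begin{proof}
The group $G_k$ is locally compact and second countable. For large $k$ it has
no small subgroups, so it is a Lie group by the Gleason--Yamabe theorem. It
acts continuously, properly, and cocompactly on the distinct triples of the
perfect compact space $Z_k$. By Carette and Dreesen \cite[Theorem A]{CD}, who
extend a theorem of Bowditch \cite{Bowd}, such a group is hyperbolic with
boundary equivariantly homeomorphic to $Z_k$. Thus $Z_k=\geo X$ for a proper
geodesic hyperbolic space $X$ with a continuous, proper, cocompact, isometric
action of $G_k$ \cite[Proposition 2.1]{CCMT}.

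Suppose first that $G_k$ fixes a point $\xi$, and let $Y=Z_k\setminus\{\xi\}$.
We recall why $G_k$ is transitive on $Y$. Let $\gamma,\gamma'$ be geodesic
lines from $\xi$ to $x,x'\in Y$. Choose $g_j\in G_k$ with
$d(g_j\gamma(j),\gamma'(j))$ bounded. Since $g_j\xi=\xi$, the distances
$d(g_j\gamma(s),\gamma'(s))$, $s\le j$, are uniformly bounded. So the $g_j$
subconverge to an element taking $x$ to $x'$.

Hence $Y$ is a manifold. Any conical data for a point of $Y$ have $q=\xi$. So
by Lemma~\ref{blowdown} each compact subset of $Y$ lies in a relatively
compact open cell. A monotone union of open cells is an open cell
\cite{Brown}, and so $Z_k$, the one-point compactification of $Y$, is a
sphere. Its dimension is $n$. Thus $G_k\acts Z_k$ is not a counterexample.

So $G_k$ has no fixed point, and is therefore non-amenable. A non-amenable
hyperbolic locally compact group that acts faithfully on its boundary is
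either totally disconnected, or acts properly and cocompactly by isometries
on a rank one symmetric space $S$ of noncompact type \cite[Lemma 5.1 and
Proposition 5.10]{CCMT}. In the second case $Z_k$ is equivariantly \qs\ to
$\geo S$ by Lemma~\ref{equivariant}. If $S$ is not a real hyperbolic space,
then every metric space \qs\ to $\geo S$ has Hausdorff dimension at least
$\topdim\geo S+1$ by Pansu \cite{Pan}, contrary to \eqref{sequence}. If it is
one, then again $G_k\acts Z_k$ is not a counterexample. Hence $G_k$ is a
totally disconnected Lie group.
\end{proof}

We may now assume that all $G_k$ are discrete.

\begin{lemma}\label{lattice}
The group $H$ is discrete.
\end{lemma}

\begin{proof}
A compact set $D\sub\G$ can be covered by finitely many open sets, say $m(D)$
of them, such that $g^{-1}g'\in\CC$ whenever $g,g'\in G_k$ lie in the same
one. Hence for every $k$ and every subgroup $\Gamma$ of $G_k$,
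\begin{equation}\label{count}
\#(D\cap\Gamma)\le m(D)\,\#(\CC\cap\Gamma).
\end{equation}
Let $\mu_k$ be the counting measure of $G_k$ divided by $\#(\CC\cap G_k)$. By
\eqref{count} these measures subconverge vaguely to a Radon measure $\mu$ on
$H$ with $\mu(\CC)\ge1$. If $h_k\to h\in H$, then left multiplication by
$h_k$ on $G_k$ and by $h$ on $H$ is a homeomorphism of $\G$ preserving every
$\mu_k$. The same holds on the right. So $\mu$ is a bi-invariant Haar measure
on $H$.

We claim that $H$ has no fixed point in $\Sph^n$. Otherwise it is a group of
similarities of $\R^n$; let $s(h)$ be the ratio of $h$. By cocompactness some
$a\in H$ has $s(a)\neq1$, and we may assume that $a(0)=0$. Conjugation by $a$
maps the compact set
$$T(R)=\{h\in H: 1/2\le s(h)\le2,\ |h(0)|\le R\}$$
onto $T(s(a)R)$. So $\mu(T(R))$ does not depend on $R>0$. The open set
$\{h: 1/2<s(h)<2,\ h(0)\ne0\}$ is then null, and hence empty. In particular,
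$hah^{-1}a^{-1}$ fixes $0$ for each $h\in H$, which forces $h(0)=0$. Thus $H$
preserves a geodesic, contrary to cocompactness.

By cocompactness $H$ also preserves no proper totally geodesic subspace. A
closed group of isometries of $\Hyp^{n+1}$ with these two properties is
discrete or contains all orientation preserving isometries \cite{CG}. We
exclude the second possibility with \cite[Corollary 11.2]{BGT}: for each $m$
there is $l$ such that a group generated by a finite symmetric set $S\ni1$ is
virtually nilpotent if it has a finite subset $A$ with $S^l\sub A$ and
$\#A^2\le m\,\#A$.

Take $m=m(\CC^2)$, where $\CC^2$ is the compact set of all defined products
of two elements of $\CC$. Choose a symmetric open neighborhood $V'$ of $e$
such that $S_k=V'\cap G_k$ satisfies $S_k^l\sub\CC$. For large $k$ the group
$\Gamma_k$ generated by $S_k$ is virtually nilpotent, since by \eqref{count}
we can take $A=\CC\cap\Gamma_k$.

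If $H$ contains all orientation preserving isometries, then its identity
component contains elements $a,b$ that map some closed round ball
$B\sub\Sph^n$ to disjoint subsets of its interior. They are products of
elements of $V'\cap H$, and hence limits of elements $a_k,b_k\in\Gamma_k$. By
\eqref{approx}, for large $k$ the maps $a_k$ and $b_k$ send the nonempty set
$p_k^{-1}(B)$ to disjoint subsets of itself. So they generate a free
semigroup, which is impossible in a virtually nilpotent group.
\end{proof}

\begin{lemma}\label{iso}
For large $k$ the groups $G_k$ and $H$ are isomorphic.
\end{lemma}

\begin{proof}
Let $V_1\sub V$ be a compact neighborhood of $e$ with $V_1\cap H=\{e\}$. The
sets $V_1\cap G_k$ converge to $\{e\}$. So for large $k$ they are closed under
products and inverses, and therefore trivial by Lemma~\ref{nss}. It follows
that two sequences $g_k,g_k'\in G_k$ with the same limit agree for large $k$.

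The uniform lattice $H$ is finitely presented. Approximating its generators,
we thus obtain homomorphisms $\pi_k\colon H\to G_k$ for large $k$, with
$\pi_k(h)\to h$ for each $h\in H$. Any sequence $c_k\in\CC\cap G_k$
subconverges to some $h\in H$, and along the subsequence it eventually equals
$\pi_k(h)$. By Lemma~\ref{generate}(iii), $\pi_k$ is onto for large $k$.

A nontrivial normal subgroup of $H$ is infinite, and so it contains a
loxodromic element of translation length at least $1$. We show that for large
$k$ no such element $h$ lies in the kernel of $\pi_k$. Fix $o\in\Hyp^{n+1}$
and $R$ with $H\cdot B(o,R)=\Hyp^{n+1}$. Choose consecutive points
$o_0,\dots,o_m=ho_0$ on the axis of $h$ with spacing in $[1,2]$, and
$h_j\in H$ with $d(h_jo,o_j)\le R$ and $h_m=hh_0$. The hyperplane orthogonal
to the axis at $o_j$ cuts off a closed round ball $D_j\sub\Sph^n$ containing
the attracting point of $h$. Put
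$$B_j=h_j^{-1}D_j,\qquad s_j=h_{j-1}^{-1}h_j.$$
Then $B_m=B_0$, and the $s_j$ lie in a finite set independent of $h$.

We have $s_jB_j\sub B_{j-1}$. The hyperplanes of these two balls meet
$\bar B(o,R+2)$ and are at distance at least $1$ from each other. So there is
$\beta>0$, independent of $h$ and $j$, such that $B_{j-1}$ contains the
$\beta$-neighborhood of $s_jB_j$ together with a ball of radius $\beta$
disjoint from this neighborhood. By \eqref{approx}, once $k$ exceeds a bound
independent of $h$, each $\pi_k(s_j)$ maps $p_k^{-1}(B_j)$ onto a proper
subset of $p_k^{-1}(B_{j-1})$. Hence
$\pi_k(h_0^{-1}hh_0)=\pi_k(s_1\cdots s_m)$ maps $p_k^{-1}(B_0)$ onto a proper
subset of itself, and $\pi_k(h)\ne1$.
\end{proof}

For large $k$ the group $H\cong G_k$ thus acts properly discontinuously and
cocompactly on the distinct triples of $Z_k$. By Bowditch's theorem
\cite{Bowd} there is an equivariant homeomorphism $Z_k\to\geo H=\Sph^n$, and
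it is \qs\ by Lemma~\ref{equivariant}. So $G_k\acts Z_k$ is not a
counterexample, and Theorem~\ref{gap} is proved. \qed

\section{$\CAT(-1)$-spaces and examples}\label{sec:ex}

Let $X$ be a proper $\CAT(-1)$-space. We equip $\geo X$ with Bourdon's metric
$\exp(-(a|b)_o)$, where $(a|b)_o$ is the Gromov product at a base point. The
isometries of $X$ preserve its cross-ratios \cite{Bou1}. This metric satisfies
Ptolemy's inequality \cite{FS}, which is a condition on cross-ratios alone.

\begin{proof}[Proof of Theorem \ref{cat}]
By Lemma~\ref{cube} we have $\Hm^n(\Lambda)>0$. So the conical points form an
infinite invariant subset of $\Lambda$, and any such subset is dense.
Proposition~\ref{finite}, with $\alpha=1$, gives a metric $\rho\le C'd$ with
the same cross-ratios as $d$, and Proposition~\ref{criterion} applies to it.

We go through the proof of that proposition with one additional choice. Let
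$\sigma=(f|_E)^{-1}$. By Kirchheim's theorem \cite{Kir}, for almost every
$y\in f(E)$ there is a seminorm on $\R^n$ such that
$$\rho(\sigma(u),\sigma(v))=\|u-v\|+o(|u-y|+|v-y|)\qquad(u,v\in f(E)).$$
Choose $x$ in Step 1 so that this holds at $y=f(x)$. Then
$\rho_\infty(u,v)=\|\phi(u)-\phi(v)\|$ on $\bar W$. The metric $\rho_\infty$
has the same cross-ratios as $d$, and $\phi(W)$ contains a ball. So
$\|\cdot\|$ is a norm satisfying Ptolemy's inequality, and it is Euclidean by
a theorem of Schoenberg \cite{Sch}. After a linear change of coordinates
$\phi$ preserves cross-ratios. So does the homeomorphism
$\psi\colon\Lambda\to\Sph^n$ built from it in Step 2.

By \cite[Th\'eor\`eme 0.1]{Bou2}, an embedding $\Sph^n\to\geo X$ that
preserves cross-ratios extends to an isometric embedding $\Hyp^{n+1}\to X$.
The image of the extension of $\psi^{-1}$ is convex. It is the union of the
geodesics with both ends in $\Lambda$, and so it is $G$-invariant.
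\end{proof}

We finish with three examples concerning the hypotheses of our theorems.

\medskip\noindent\emph{Actions with a fixed point.}
For $n\ge2$ and $1/2\le\beta<1$ give $\R^{n-1}\times\R$ the metric
$|x-x'|+|y-y'|^\beta$. The translations and the maps
$(x,y)\mapsto(tx,t^{1/\beta}y)$ generate a group of similarities. Its action
on the one-point compactification, metrized as in \cite[Lemma 2.2]{BK} and
scaled to diameter $1$, is admissible with data independent of $\beta$. (Move
the closest pair of a triple to a pair at distance $1$ containing the origin,
and use \eqref{zc}.) The Hausdorff dimension $n-1+1/\beta$ tends to $n$ as
$\beta\to1$. No \qs\ map lowers it, since the space contains the product of
an interval with an Ahlfors regular space of dimension $n-2+1/\beta$ (see
\cite{MT}). So the last assertion of Theorem~\ref{gap} fails in the presence
of a fixed point.

\medskip\noindent\emph{Free products.}
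Let $\Gamma$ be a discrete torsion-free group of isometries of $\Hyp^{n+1}$,
and let $P(s)=\sum_{\gamma\in\Gamma}e^{-sd(o,\gamma o)}$. Attach a loop of
length $L$ to $\Hyp^{n+1}/\Gamma$ at the image of $o$. The universal cover $X$
is a proper $\CAT(-1)$-space on which $G=\Gamma*\mathbb Z$ acts. It consists
of copies of $\Hyp^{n+1}$, which we call \emph{sheets}, joined by segments of
length $L$. The \emph{depth} of a sheet is the number of segments separating
it from the base point. Using $G$, we identify each sheet with $\Hyp^{n+1}$
so that its point nearest to the base point is $o$.

The boundary $\geo X$ is disconnected. It is the union of countably many
spheres and the set $T$ of ends of rays that cross infinitely many segments.
All points of $T$ are conical. Covering $T$ by the shadows of the points $o$
in the sheets of depth $j$ gives
\begin{equation}\label{tree}
\Hm^s(T)\le\liminf_{j\to\infty}\big(2e^{-sL}P(s)\big)^j .
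\end{equation}
If $\Gamma$ is cocompact, then $G\acts\geo X$ preserves cross-ratios, is
cocompact on triples, and has no fixed point. By \eqref{tree},
$\hdim\geo X\to n$ as $L\to\infty$. So $\eps$ in Theorem~\ref{gap} cannot
depend only on $n$ and $\eta$.

\medskip\noindent\emph{Null sets of non-conical points.}
The two cases of Theorem~\ref{general} suggest that $\Hm^n(N)=0$ might always
suffice. A deformation of the previous example shows that it does not.

\begin{proposition}\label{counter}
There is a uniformly \qm\ action on a disconnected compact metric space $Z$
with $\topdim Z=\hdim Z=1$ such that the conical points are dense and
$\Hm^1(N)=0$.
\end{proposition}

\begin{proof}
Let $\Gamma_0$ be a closed surface group acting on the unit disk, $o=0$, and
let $\Gamma$ be a normal subgroup with free non-abelian quotient. Then
$P(1)<\infty$, because the quotient is not amenable \cite{Brooks}. Put
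$F(z)=\dist(z,\Gamma o)$. For an arc $I\sub\Sph^1$ of length $2\pi t$ with
midpoint $w$, let $z_I=(1-t)w$.

We claim that there are $A$ and $m\ge4$ such that, if $F(z_I)\ge A$, then one
of the $m$ equal subarcs $I'$ of $I$, other than the two outer ones, satisfies
$F(z_{I'})\le F(z_I)-5$. Let $\xi$ be a fixed point of a nontrivial element
of $\Gamma$. Choose $D$ so that $F\le D$ on the ray $[o,\xi)$ and every point
is within $D$ of $\Gamma_0o$. Put $A=2D+10$. If $F(z_I)\ge A$, there is
$g\in\Gamma_0$ with $d(z_I,go)\le A+D$ and $F(go)\le F(z_I)-D-10$. The image
under $g^{-1}$ of the middle third of $I$ has length bounded below, and
$\Gamma\xi$ is dense in $\Sph^1$. So $\zeta=g\gamma\xi$ lies in that middle
third for some $\gamma$ in a fixed finite subset of $\Gamma$. Since $F$ is
constant on $g\Gamma o=\Gamma go$, we have $F\le F(z_I)-10$ on the ray
$[g\gamma o,\zeta)$. This ray starts at bounded distance from $(1-t)\zeta$. So
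for large $m$, independent of $I$, it passes within distance $1$ of
$(1-t/m)\zeta$. That point is within $\pi$ of $z_{I'}$, where $I'\ni\zeta$.
The claim follows.

For $R\ge0$ define a probability measure $\mu_R$ by repeatedly dividing arcs
into $m$ equal parts, starting with $\Sph^1$. In the first $R$ generations
divide the mass equally. After that give a small fraction $\kappa$ of the mass
of $I$ to each part except one inner part, which receives the rest; let this
part be $I'$ if $F(z_I)\ge A$. The fraction given to the outer parts depends
only on the generation. So adjacent arcs of one generation have comparable
mass, and the measures $\mu_R$ are uniformly doubling. Along the arcs
containing a $\mu_R$-random point, the increments of $F(z_I)\ge 0$ are bounded
in terms of $m$. If $\kappa$ is small, then after generation $R$ they have
conditional mean at most $-1$ whenever $F(z_I)\ge A$. Hence almost surely
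$F(z_I)<A$ infinitely often, and the point is conical for $\Gamma$.

Let $\phi_R$ be the orientation preserving homeomorphism of $\Sph^1$ that
carries $\mu_R$ to normalized length and fixes the division points of
generation $R$. These maps are uniformly \qs\ and tend to the identity. Their
Douady--Earle extensions $\Phi_R$ are uniformly bi-Lipschitz on $\Hyp^2$ and
tend to the identity locally uniformly \cite{DE}. Composing them with
isometries that tend to the identity, we may assume that $\Phi_R(o)=o$. The
sets $\Phi_R(\Gamma o)$ are uniformly separated. So for $s>1$ the sums
$P_R(s)=\sum_\gamma e^{-sd(o,\Phi_R(\gamma o))}$ are finite and have uniformly
small tails, and $P_R(s)\to P(s)\le P(1)$.

Form $X$ as above with $2e^{-L}P(1)<1$, and replace the metric on each sheet
of depth $R$ by its pull-back under $\Phi_R$. The resulting $\CAT(-1)$-space
$X'$ is bi-Lipschitz to $X$, so the action of $G$ on $Z=\geo X'$ is uniformly
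\qm\ \cite{Pau}. The points of $T$ and $\Hm^1$-almost all points of each
circle are conical. The right side of \eqref{tree} is replaced by
$\liminf_j\prod_{R<j}2e^{-sL}P_R(s)$, which is $0$ for every $s>1$. Thus
$\hdim Z=1$. As $Z$ contains circles, $\topdim Z=1$ as well.
\end{proof}

\end{document}
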